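\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{ass}[thm]{Assumption}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{\bf Remark}
\newtheorem{definition}[thm]{\bf Definition}
\numberwithin{equation}{section}

\title{Hyperbolic--parabolic systems with shocks:\\
global BV solutions under the Shizuta--Kawashima condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

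\begin{document}
\maketitle

\begin{abstract}
We consider general one-dimensional systems of conservation laws in which diffusion acts on only some of the unknowns, so that the others can carry shocks. Assuming a convex entropy, the Shizuta--Kawashima condition and Lax's conditions on the hyperbolic part, we construct global entropy solutions for small data whose hyperbolic part is merely of locally bounded variation, and we show that they relax to equilibrium. This carries Kawashima's global existence theorem from smooth solutions to the setting of Glimm's theorem, for any number of hyperbolic and parabolic unknowns.
\end{abstract}

\section{Introduction}

In most models of continuum physics, dissipation acts on some unknowns and not on others. A plasma, for instance, can be resistive and conduct heat while its viscosity is negligible. The unknowns which are not diffused keep their hyperbolic character: they transport discontinuities and may form shocks from smooth data.

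This paper deals with the general one-dimensional system of this kind, for $u(t,x)\in\R^{d_1}$ and $z(t,x)\in\R^{d_2}$, with $t\ge0$ and $x\in\R$:
\begin{align}
\p_t u+\p_x f(u,z)&=0,\label{eq:u}\\
\p_t a(u,z)+\p_x g(u,z)&=\p_x\big(B(u,z)\,\p_x z\big).\label{eq:z}
\end{align}
The functions $f,a,g$ and the matrix $B$ are smooth near a constant state. We take this state to be the origin and we normalise $f,a,g$ to vanish there. The initial data are $(u_0,z_0)$. Our goal is to construct global solutions when $u_0$ is small but discontinuous.\\

\textbf{Physical relevance.} System~\eqref{eq:u}--\eqref{eq:z} is the normal form of viscous conservation laws with a dissipative entropy and a fixed set of first-order equations~\cite{KS88,Serre10}. It contains the Navier--Stokes--Fourier equations, thermoelasticity, and several regimes of magnetohydrodynamics. An example which shows all the features treated here is an inviscid plasma with resistivity $\nu>0$ and heat conductivity $\kappa>0$. In mass coordinates it obeys
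\begin{equation}\label{eq:mhd}
\begin{gathered}
\p_t\mathsf v=\p_x\mathsf u_1,\qquad
\p_t\mathsf u_1+\p_x\mathsf p=0,\qquad
\p_t\mathsf u_\perp=\mathsf b_1\p_x\mathsf b,\qquad
\p_t(\mathsf v\mathsf b)-\mathsf b_1\p_x\mathsf u_\perp=\p_x\Big(\frac{\nu\,\p_x\mathsf b}{\mathsf v}\Big),\\
\p_t\mathsf E+\p_x\big(\mathsf p\,\mathsf u_1-\mathsf b_1\mathsf b\cdot\mathsf u_\perp\big)
=\p_x\Big(\frac{\kappa\,\p_x\theta+\nu\,\mathsf b\cdot\p_x\mathsf b}{\mathsf v}\Big).
\end{gathered}
\end{equation}
Here $\mathsf v$ is the specific volume, $\theta$ the temperature, $\mathsf u=(\mathsf u_1,\mathsf u_\perp)\in\R^3$ the velocity, and $(\mathsf b_1,\mathsf b)\in\R^3$ the magnetic field, with $\mathsf b_1$ constant. The total pressure and energy are $\mathsf p=\mathsf R\theta/\mathsf v+|\mathsf b|^2/2$ and $\mathsf E=c_v\theta+(|\mathsf u|^2+\mathsf v|\mathsf b|^2)/2$. There are four hyperbolic unknowns, with a double characteristic speed, and three coupled parabolic ones. Across a shock, $\mathsf v$ and $\mathsf u_1$ jump while $\theta$ and $\mathsf b$ stay continuous.\\

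\textbf{Comparison with the literature.} Without the unknown $z$, Glimm's theorem~\cite{Glimm} gives global entropy solutions for data of small variation. Dafermos and Hsiao~\cite{DH82} and Dafermos~\cite{Daf06,Daf13,Daf16} extended it to balance laws with dissipative sources of order zero.

With partial diffusion, the general theory is due to Kawashima~\cite{Kaw}; see also~\cite{SK85,LZ}, and~\cite{KO} for magnetohydrodynamics. Under a coupling condition, it gives global solutions for data which are small in a Sobolev space embedded in $C^1$. Shocks are thus excluded. They cannot be ignored, since even in thermoelasticity smooth solutions with steep data break down in finite time~\cite{DH86,HM}.

Discontinuous solutions are well understood for the Navier--Stokes equations, through the work of Hoff~\cite{Hoff}, Liu and Yu~\cite{LY}, and Wang, Yu and Zhang~\cite{WYZ}. There~\eqref{eq:u} is a single linear equation and the jumps do not move in mass coordinates, so waves neither form nor interact. The recent rough-data theory in thermoelasticity~\cite{Winkler} also has a linear wave operator. The compensated compactness result~\cite{CD} concerns media without heat conduction, and the convex integration solutions of~\cite{CFK} are multidimensional.

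We are not aware of a counterpart of Glimm's theorem for the class~\eqref{eq:u}--\eqref{eq:z}, and we prove one here. The hypotheses are those of Kawashima together with those of Glimm. In particular, the diffusion matrix need not be symmetric or diagonalisable, and the characteristic speeds may be multiple. The main tool is the corrected derivative which Elbar and Santambrogio~\cite{ES}, building on M\'esz\'aros and Parker~\cite{MP}, used for a cross-diffusion system. Section~\ref{sec:sketch} explains its role and lists the other ideas we borrow.\\

\textbf{Notations and functional settings.} Subscripts $u,z$ denote partial derivatives in the variables $(u,z)$, and a bar denotes the value at the origin. We set
$$
A=\bar f_u,\qquad E=a_z,\qquad H=g_z-a_uf_z,\qquad N=g_u-a_uf_u .
$$
For smooth solutions, \eqref{eq:z} reads $E\p_tz+H\p_xz+N\p_xu=\p_x(B\p_xz)$. For a function or a measure on $\R$ we write $\|F\|_\ul=\sup_y\int_{[y,y+1]}|F|$. On a strip $[0,T]\times\R$ we write $\|F\|_{p,q}=\sup_y\|F\|_{L^p(0,T;L^q(y,y+1))}$. The size of a state is
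$$
\cN(u,z)=\|u\|_\infty+\|\p_xu\|_\ul+\|z\|_\infty+\|\p_xz\|_\infty .
$$
Unless stated otherwise, the constants $c,C>0$ depend only on the system.

\subsection{Main result}

\begin{ass}\label{ass}
The following conditions hold near the origin.
\begin{enumerate}
\item[(A1)] \emph{Entropy.} The map $(u,z)\mapsto U=(u,a)$ is a diffeomorphism. There are smooth functions $\eta(U),q(U)$, vanishing at $0$, with $D\eta(0)=0$, $D^2\eta>0$ and $dq=D\eta\cdot d(f,g)$. Moreover $z=D_a\eta$, and $\xi\cdot\bar B\xi>0$ for $\xi\ne0$.
\item[(A2)] \emph{Lax's conditions.} The eigenvalues $\lambda_1<\dots<\lambda_p$ of $f_u(u,z)$ have constant multiplicities. For the flux $f(\cdot,z)$, each of them is either simple and genuinely nonlinear for all $z$, or linearly degenerate for all $z$.
\item[(A3)] \emph{Shizuta--Kawashima condition.} $\bar Nr\neq0$ for every eigenvector $r$ of $A$.
\end{enumerate}
\end{ass}

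Condition (A3) says that no characteristic direction of the full first-order system lies in the kernel of the diffusion.

\begin{definition}[Entropy solution]\label{def}
A pair $(u,z)$, with values in a small ball around the origin, is an \emph{entropy solution} if
\begin{enumerate}
\item it is continuous in time with values in $L^1_{\rm loc}(\R)$, it equals $(u_0,z_0)$ at $t=0$, and $\p_xz\in L^\infty$;
\item it satisfies \eqref{eq:u}--\eqref{eq:z} in the sense of distributions;
\item it satisfies, in the sense of distributions,
\begin{equation}\label{eq:entropy}
\p_t\eta+\p_xq\le\p_x(z\cdot B\p_xz)-\p_xz\cdot B\p_xz .
\end{equation}
\end{enumerate}
\end{definition}

\begin{thm}[Global existence and decay]\label{thm:main}
Under Assumption~\ref{ass} there are $\delta_0,c,C>0$ with the following property. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $\delta_*:=\cN(u_0,z_0)+\|(u_0,z_0)\|_{L^2(\R)}\le\delta_0$;
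\item[(b)] the data are $1$-periodic, $(u_0,a(u_0,z_0))$ has mean zero, and $\delta_*:=\cN(u_0,z_0)\le\delta_0$.
\end{enumerate}
Then \eqref{eq:u}--\eqref{eq:z} has an entropy solution on $[0,\infty)\times\R$ such that
$$
\sup_{t\ge0}\cN(u(t),z(t))\le C\delta_*,\qquad \lim_{t\to\infty}\cN(u(t),z(t))=0 .
$$
In case (b) this solution is periodic and $\cN(u(t),z(t))\le C\delta_*e^{-ct}$.
\end{thm}

\begin{remark}
\begin{itemize}
\item The theorem applies to~\eqref{eq:mhd} near any constant state with $\mathsf v,\theta>0$, provided $\mathsf b_1\ne0$. Up to affine normalisations, $\eta=-c_v\log\theta-\mathsf R\log\mathsf v$ and $z=(\mathsf b/\theta,-1/\theta)$, and
$$
\p_xz\cdot B\p_xz=\frac{\nu|\p_x\mathsf b|^2}{\mathsf v\theta}+\frac{\kappa|\p_x\theta|^2}{\mathsf v\theta^2}.
$$
At fixed $z$ the speeds are $\pm\sqrt{\mathsf R\theta}/\mathsf v$, which are genuinely nonlinear, and the double speed $0$. An eigenvector for the speed $0$ changes only $\mathsf u_\perp$, so $\bar Nr\neq0$ because $\mathsf b_1\ne0$. An acoustic eigenvector with $\bar Nr=0$ would be a characteristic direction of the ideal system with non-zero speed, hence isentropic. This is impossible, as it changes $\mathsf v$ and not $\theta$.
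\item The variation is measured on unit intervals, so the total variation on $\R$ may be infinite.
\item We do not address uniqueness. We also need $z_0$ to be Lipschitz, whereas for the Navier--Stokes equations the results of~\cite{Hoff,LY,WYZ} allow jumps in $z_0$.
\end{itemize}
\end{remark}

\subsection{Sketch of proof}\label{sec:sketch}

Differentiating~\eqref{eq:u} to estimate the variation of $u$ produces the term $f_z\p_{xx}z$. The same obstacle appears in~\cite{ES}, where the logarithm $r$ of a ratio of densities is forced by the gradient of a parabolic unknown $S$. The remedy found there is to estimate in $L^1$ the quantity $\p_xr-\gamma(x)y(S)$, with $y$ chosen so that the equation for $S$ cancels the second derivatives. Accordingly, we consider
$$
\omega=\p_xu+Pz+Ku,\qquad P=\bar f_z\bar B^{-1}\bar E .
$$
For the linearised system the term $Pz$ removes $\p_{xx}z$, and one finds
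$$
\p_t\omega+A\p_x\omega=-(D-AK+KA)\,\omega+O(|u|+|z|+|\p_xz|),\qquad D=\bar f_z\bar B^{-1}\bar N .
$$
The cancellation thus leaves a term of order zero. By (A1) and (A3), the diagonal blocks of $D$ are positive, and $K$ can be chosen to remove the other blocks. Every family of waves is then damped. The term $Ku$ is Dafermos's redistribution of damping~\cite{Daf06,Daf13}, and $K$ plays the role of Kawashima's compensating matrix. For the Navier--Stokes equations, $\p_xu+Pz$ is the linearisation of a quantity which goes back to Kanel'~\cite{Kanel}.

For a system one cannot multiply by the sign of $\omega$, as in~\cite{ES}. Instead we apply Glimm's scheme, with fractional steps as in~\cite{DH82}, to an approximate primitive $w$ of $\omega$. The flux depends on $z$, and a wave is partly reflected whenever $z$ changes along its path. We therefore need a bound on $\p_tz$ in $L^1_tL^\infty_x$, although the equation for $z$ has discontinuous coefficients and a measure as source. A bound on the mass of these measures misses this estimate by a logarithm. We use the additional fact that they are carried by Lipschitz curves, a crude form of Liu's wave tracing~\cite{Liu77}. This is combined with the classical bound on heat double-layer potentials and with a matrix version of Levi's parametrix in Liouville's variable.

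The outcome is that, over a fixed time, a norm comparable to $\cN$ contracts up to an error bounded by $\|(u,z)\|_\ul$. This is a BV analogue of the damping estimates of~\cite{MZ}. The entropy controls the error for all times, and we iterate.

\section{Estimates on $z$}

We fix an integer $\Lambda$ larger than all the $|\bar\lambda_i|$, and we work on $[0,T]\times\R$ with $T\le1$. We denote by $[F]$ the infimum of the numbers $m$ with the following property. For every $y$ there are finitely many $\Lambda$-Lipschitz curves $\gamma_i$, radii $r_i>0$ and weights $\pi_i\ge0$ such that
$$
\sum_i\pi_i\le m,\qquad |F(t,x)|\le\sum_i\frac{\pi_i}{2r_i}\one_{\{|x-\gamma_i(t)|\le r_i\}}\quad\text{on }[0,T]\times[y,y+1].
$$
This quantity is subadditive and monotone in $|F|$, and $\sup_t\|F(t)\|_\ul\le[F]\le\|F\|_\infty$. We also set
$$
\Gamma(\rho,x)=|x|\rho^{-3/2}e^{-cx^2/\rho},\qquad \cM\varphi(t)=\sup_{0<r\le t}\frac1r\int_{t-r}^t\varphi .
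$$
The constant $c$ in $\Gamma$ may decrease from one line to the next.

\begin{lemma}\label{lem:layer}
For all $\varphi\ge0$, $t\le T$ and $x_0\in\R$,
$$
\int_0^t\!\!\int_\R\Gamma(t-s,x-x_0)\,|F(s,x)|\,\varphi(s)\,dx\,ds\le C\,[F]\,\cM\varphi(t).
$$
\end{lemma}

\begin{proof}
For $|x|\ge1$ and $\rho\le1$ we have $\Gamma(\rho,x)\le Ce^{-|x|}$. So the region $|x-x_0|\ge1$ contributes at most $C[F]\int_0^t\varphi$. In the remaining region, each tube is an average of translates of a curve, and it suffices to treat one $\Lambda$-Lipschitz curve $\gamma$. Let $d=|\gamma(t)-x_0|$ and $\rho=t-s$. Then $|\gamma(s)-x_0|\le d+\Lambda\rho$ and $|\gamma(s)-x_0|^2\ge d^2/2-\Lambda^2\rho^2$, whence
$$
\Gamma(\rho,\gamma(s)-x_0)\le C\big(d\,(d^2+\rho)^{-3/2}+\rho^{-1/2}\big).
$$
The right-hand side is non-increasing in $\rho$, and its integral over $(0,1)$ is bounded independently of $d$. Its integral against $\varphi(t-\rho)$ is therefore at most $C\cM\varphi(t)$.
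\end{proof}

In the rest of this section, \emph{smooth} means that the derivatives of all orders $\ge0$ are bounded. No estimate depends on these bounds.

\begin{lemma}\label{lem:linear}
Let $\bar M$ be a real matrix with spectrum in $\{\operatorname{Re}>0\}$. Let $M,b,W,F,R,W_0,W_1$ be smooth, with $\|M-\bar M\|_\infty$ small enough in terms of $\bar M$, and
$$
\p_tW=\p_{xx}(MW)+\p_x(bW+F)+R,\qquad W(0)=\p_xW_0+W_1 .
$$
Let $\ell=M^{-1/2}$ be the principal root. Assume that $|b|\le C_0+b'$ and, for all $t,x,x'$,
$$
[\p_xM]+[b']\le m,\qquad\Big|\int_x^{x'}\p_t\ell\Big|\le m(1+|x-x'|).
$$
Then, with $\vartheta=m+C_0\sqrt T$ and $C=C(\bar M,\Lambda)$,
\begin{equation}\label{eq:lin1}
\|W\|_{3/2,\infty}\le C\big(\|W_0\|_\infty+\|W_1\|_\ul+[F]+\|R\|_{1,1}+\vartheta\|W\|_{3/2,\infty}\big).
\end{equation}
If $R=0$ and $W_1=0$, then also
\begin{equation}\label{eq:lin2}
\|W(t)\|_\infty\le C\big(\min\{\|W(0)\|_\infty,\,t^{-1/2}\|W_0\|_\infty\}+[F]+\vartheta\|W\|_\infty\big).
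\end{equation}
\end{lemma}

\begin{proof}
We fix $t$, $y$ and $x_0\in[y,y+1]$, and we translate so that $x_0=0$. For a matrix $X$ let $\cG(X)=(4\pi)^{-1/2}e^{-X^2/4}$. With $\rho=t-s$, we use the test matrix
$$
\cP(s,x)=\rho^{-1/2}\cG(X),\qquad X=\rho^{-1/2}Y,\qquad Y(s,x)=\int_0^x\ell(s,x')\,dx' .
$$
Both $\ell$ and $Y/x$ lie in a small convex neighbourhood of $\bar M^{-1/2}$. For $L$ in this neighbourhood, $|e^{-rL^2}|\le Ce^{-cr}$ for $r\ge0$. Duhamel's formula for the derivatives of the exponential then gives, for $\xi\in\R$,
$$
|D^j\cG(\xi L)|\le Ce^{-c\xi^2}\quad(0\le j\le3),\qquad |D\cG(\xi L)|\le C|\xi|e^{-c\xi^2}.
$$
Hence $|\cP|\le C\rho^{-1/2}e^{-cx^2/\rho}$ and $|\p_x\cP|\le C\Gamma$. We compute
$$
\p_s\cP+(\p_{xx}\cP)M=\rho^{-3/2}\mathcal E(X,\ell)+\rho^{-1}D\cG(X)[\p_sY]+\rho^{-1}D\cG(X)[\p_x\ell]\,M,
$$
where
$$
\mathcal E(X,L)=\tfrac12\cG(X)+\tfrac12D\cG(X)[X]+D^2\cG(X)[L,L]\,L^{-2}.
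$$
When $X=\xi L$ all the matrices commute, and $\mathcal E(\xi L,L)=0$ is the scalar heat equation. Since $Y-x\ell=-\int_0^xx'\p_x\ell(s,x')\,dx'$, the mean value theorem yields
$$
|\mathcal E(X,\ell)|\le C\rho^{-1/2}e^{-cx^2/\rho}\,\Big|\int_0^x|x'|\,|\p_xM(s,x')|\,dx'\Big| .
$$
As $\rho\le1$, the Gaussians absorb any factor $e^{|x|}$. Using Fubini's theorem, $|\p_sY|\le m(1+|x|)$ and $\int\Gamma\,dx=C\rho^{-1/2}$, we obtain
\begin{equation}\label{eq:error}
\int_\R e^{|x|}\,\big|\p_s\cP+(\p_{xx}\cP)M\big|\,dx\le C\int_\R\Gamma(\rho,x)|\p_xM|\,dx+Cm\rho^{-1/2}.
\end{equation}

By the holomorphic functional calculus, $\int\cG(\xi L)\,d\xi=L^{-1}$. Thus $\int\cP W\,dx\to(M^{1/2}W)(t,0)$ as $s\to t$, and
$$
(M^{1/2}W)(t,0)=\int_\R\cP(0)W(0)+\int_0^t\!\!\int_\R\Big(\big(\p_s\cP+(\p_{xx}\cP)M\big)W-\p_x\cP\,(bW+F)+\cP R\Big).
$$
The first term is at most $C\|W(0)\|_\infty$. After an integration by parts, it is also at most $Ct^{-1/2}(\|W_0\|_\infty+\|W_1\|_\ul)$. Next, let
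$$
\varphi(s)=\sup_xe^{-|x-y|}|W(s,x)|,\qquad r(s)=\int_\R e^{-|x-y|}|R(s,x)|\,dx .
$$
We use~\eqref{eq:error}, Lemma~\ref{lem:layer} and $\int_0^t\rho^{-1/2}\varphi\,ds\le2\sqrt t\,\cM\varphi(t)$. They bound the double integral, uniformly in $x_0\in[y,y+1]$, by
$$
C\Big([F]+\vartheta\,\cM\varphi(t)+\int_0^t(t-s)^{-1/2}r(s)\,ds\Big).
$$
This gives~\eqref{eq:lin2}. Since $\|\varphi\|_{L^{3/2}}\le C\|W\|_{3/2,\infty}$ and $\|r\|_{L^1}\le C\|R\|_{1,1}$, the maximal theorem in $L^{3/2}$ and Young's inequality give~\eqref{eq:lin1}.
\end{proof}

\begin{proposition}[Estimates on $z$]\label{prop:z}
There are $m_0,\tau_0,C>0$ with the following property. Let $T\le\tau_0$, and let $v,S,S',S'',z_0$ be smooth, with $\p_tS=\p_xS'+S''$ and
$$
\|v\|_\infty+[\p_xv]+[\p_tv]\le m_0,\qquad m:=[S]+[S']+\|S''\|_{1,1}+\|z_0\|_\infty+\|\p_xz_0\|_\infty\le m_0 .
$$
Then the problem
\begin{equation}\label{eq:par}
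E(v,z)\p_tz+H(v,z)\p_xz=\p_x\big(B(v,z)\p_xz\big)+S,\qquad z(0)=z_0,
\end{equation}
has a unique smooth solution on $[0,T]$, and
\begin{gather}
\|z\|_\infty+\|\p_xz\|_\infty+\|\p_tz\|_{3/2,\infty}+\|\p_{xx}z\|_{3/2,1}+\sup_{t,\,|x-x'|\le1}\Big|\int_x^{x'}\p_tz\Big|\le Cm,\label{eq:z1}\\
\|\p_xz(t)\|_\infty\le\tfrac12\|\p_xz_0\|_\infty+C\big(t^{-1/2}\|z_0\|_\infty+[S]\big).\label{eq:z2}
\end{gather}
\end{proposition}

\begin{proof}
By (A1), $E=(D^2_{aa}\eta)^{-1}$ is symmetric positive definite. Hence the similar matrices $\bar E^{-1}\bar B$ and $\bar B\bar E^{-1}$ have their spectrum in $\{\operatorname{Re}>0\}$, and~\eqref{eq:par} is parabolic in the sense of Petrovskii. By the classical theory~\cite{Eid} it has a unique local smooth solution. The linear H\"older estimates continue this solution as long as $z$ stays small, $\p_xz$ stays bounded and $z$ stays H\"older continuous in time. It is therefore enough to prove the estimates on an interval where $\|z\|_\infty+\|\p_xz\|_\infty\le\sqrt{m_0}$. Indeed, for small $m_0$, \eqref{eq:z1} improves this bound and makes $z$ $\frac13$-H\"older in time.

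On such an interval, every smooth function $\Theta(v,z)$ satisfies $[\p_x\Theta]\le C\sqrt{m_0}$. Moreover
$$
\Theta\,\p_tz=\p_x(\Theta E^{-1}B\p_xz)-\p_x(\Theta E^{-1})B\p_xz+\Theta E^{-1}(S-H\p_xz),
$$
so that
\begin{equation}\label{eq:mean}
\Big|\int_x^{x'}\Theta\,\p_tz\Big|\le C\big(\|\p_xz\|_\infty+[S]\big)(1+|x-x'|).
\end{equation}
Thus $M=E^{-1}B$ and $M=BE^{-1}$ both satisfy the hypotheses of Lemma~\ref{lem:linear}, with $C\sqrt{m_0}$ in place of $m$. In the two applications below, $|b|\le C+C(|\p_xv|+|\p_xz|)$. So $\vartheta\le C(\sqrt{m_0}+\sqrt{\tau_0})$, which is as small as we wish.

The function $W=\p_xz$ solves the linear equation with
$$
M=E^{-1}B,\quad b=-\p_x(E^{-1})B-E^{-1}H,\quad F=E^{-1}S,\quad R=0,\quad W_0=z_0,\quad W_1=0 .
$$
By~\eqref{eq:lin2}, $\|\p_xz\|_\infty\le C(\|\p_xz_0\|_\infty+[S])$. Inserting this in~\eqref{eq:lin2} gives~\eqref{eq:z2}.

Differentiating~\eqref{eq:par} in time, we see that $W=E\p_tz$ solves the linear equation with $M=BE^{-1}$ and
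\begin{gather*}
bW=-(\p_xB)\p_tz+B_z[\p_tz]\,\p_xz-H\p_tz,\qquad F=B_u[\p_tv]\,\p_xz+S',\\
R=(\p_xH)\p_tz-(\p_tH)\p_xz+S'',\qquad W_0=B\p_xz_0,\qquad W_1=S(0)-H\p_xz_0 .
\end{gather*}
Here $\|W_0\|_\infty+\|W_1\|_\ul+[F]\le Cm$ and $\|R\|_{1,1}\le Cm+C\sqrt{m_0}\,\|W\|_{3/2,\infty}$. So~\eqref{eq:lin1} gives $\|\p_tz\|_{3/2,\infty}\le Cm$. The bound on $z$ follows by integration in time, the bound on $\p_{xx}z$ follows from~\eqref{eq:par}, and the last term in~\eqref{eq:z1} is bounded by~\eqref{eq:mean}.
\end{proof}

\section{The equations on $w$ and $z$}

\textbf{The damping matrix.} We set $\psi=\eta-z\cdot a$ and $\chi=q-z\cdot g$, as functions of $(u,z)$. By (A1),
\begin{equation}\label{eq:psi}
\psi_u=D_u\eta,\qquad\psi_z=-a,\qquad\chi_u=\psi_uf_u,\qquad\chi_z=\psi_uf_z-g .
\end{equation}
The matrix $\psi_{uu}$ is a Schur complement of $D^2\eta$, so it is positive definite. Thus $(\psi,\chi)$ is a convex entropy pair for~\eqref{eq:u} at fixed $z$, and $\psi_{uu}f_u$ is symmetric. Equating the mixed derivatives of $\chi$ gives $N=f_z^{\mathsf T}\psi_{uu}$.

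After a linear change of the variable $u$, we may assume that $\bar\psi_{uu}$ is the identity. Then $A$ is symmetric, with orthogonal spectral projections $\Pi_1,\dots,\Pi_p$, and $D=\bar f_z\bar B^{-1}\bar N=\bar N^{\mathsf T}\bar B^{-1}\bar N$. We define
$$
P=\bar f_z\bar B^{-1}\bar E,\qquad K=\sum_{i\ne l}\frac{\Pi_iD\Pi_l}{\bar\lambda_i-\bar\lambda_l},\qquad\beta=\sum_i\Pi_iD\Pi_i,
$$
so that
\begin{equation}\label{eq:K}
\beta+AK-KA=D .
\end{equation}
By (A1) and (A3), $r\cdot\beta r=\bar Nr\cdot\bar B^{-1}\bar Nr>0$ for every eigenvector $r$ of $A$. For $\sigma\in\R^{d_1}$ we write $\sigma_i=\Pi_i\sigma$. From now on, $|\sigma|$ denotes the sum of the Euclidean norms of the $\sigma_i$. There is $\beta_0>0$ such that, for small $h>0$ and every $i$,
\begin{equation}\label{eq:beta}
|(1-h\beta)\sigma_i|\le(1-2\beta_0h)|\sigma_i| .
\end{equation}

\textbf{The corrected unknown.} Let $\varrho$ be a smooth even probability density supported in $[-r_0,r_0]$, where $r_0\le1$ and $r_0|K|\le\frac12$. We use the local antiderivative
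$$
IF(x)=\int\varrho(x')\Big(\int_{x-x'}^xF\Big)dx',\qquad\text{for which}\qquad \p_xI=1-J,\quad JF=\varrho*F .
$$
It is a convolution, with $\|IF\|_\infty\le\|F\|_\ul$ and $\|IF\|_\infty\le r_0\|F\|_\infty$. In particular, $1+KI$ is invertible on $L^\infty$ by a Neumann series. We set
\begin{equation}\label{eq:w}
w=u+\phi,\qquad\phi=I(Ku+Pz)=(1+KI)^{-1}I(Kw+Pz).
\end{equation}
Up to the smooth term $J(Ku+Pz)$, the derivative $\p_xw$ is the quantity $\omega$ of Section~\ref{sec:sketch}. Equation~\eqref{eq:u} formally becomes $\p_tw+f_u\p_xw=-\beta w+G(w,u,z)$, where
\begin{equation}\label{eq:G}
G(w,u,z)=\beta w+I\big(P\p_tz-K\p_xf(u,z)\big)+f_u(u,z)(1-J)(Ku+Pz)-f_z(u,z)\p_xz .
\end{equation}

\textbf{The Riemann problem at fixed $z$.} We recall Lax's construction~\cite{Lax}; see~\cite[Ch.~3--4]{Serre} for multiple eigenvalues. Under (A2), two small states $u_-,u_+$ are joined by a self-similar solution $\cR(x/t)$ of~\eqref{eq:u}, made of $p$ waves with speeds in $(-\Lambda,\Lambda)$. The $i$-th wave has a strength $\sigma_i\in\operatorname{Ran}\Pi_i$.
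\begin{itemize}
\item For a linearly degenerate field, the wave is a contact discontinuity along an integral manifold of the eigenspace. We take for $\sigma_i$ the image of the jump under $\Pi_i$.
\item For a genuinely nonlinear field, let $r_i$ be the unit eigenvector along which $\lambda_i$ increases, and identify $\sigma_i$ with its coordinate along $\bar r_i$. If $\sigma_i\ge0$, the wave is the rarefaction given by the flow of $r_i$ at time $\sigma_i$. If $\sigma_i<0$, it is a shock. The shock curve is parametrised smoothly, with derivative $r_i$ at $\sigma_i=0$.
\end{itemize}
The map $(u_-,u_+,z)\mapsto\sigma$ is $C^{1,1}$, and its derivative in $u_+$ at the origin is the identity. The shocks dissipate every convex entropy, and the other waves conserve it.

For any smooth pair $(\Theta,\Xi)(u,z)$ we define the \emph{production} of the fan by
\begin{equation}\label{eq:prod}
\mu_\Theta=\Xi(u_+,z)-\Xi(u_-,z)+\int_{-\Lambda}^\Lambda\Theta(\cR(\xi),z)\,d\xi-\Lambda\big(\Theta(u_-,z)+\Theta(u_+,z)\big).
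\end{equation}
It is a sum over the waves. A discontinuity of speed $s$ contributes the jump of $\Xi-s\Theta$, and a rarefaction contributes $\int_0^{\sigma_i}(\Xi_u-\lambda_i\Theta_u)r_i$. These expressions agree to first order at $\sigma_i=0$, so $\mu_\Theta$ is $C^{1,1}$. The production is zero for $(u,f)$ and non-positive for $(\psi,\chi)$. We write $\mu$ for the production of $(a,g)$. Since $(g_u-\lambda_ia_u)r=Nr$ on the $i$-th eigenspace,
\begin{equation}\label{eq:first}
|\sigma-(u_+-u_-)|+|\mu-\bar N(u_+-u_-)|\le C(|u_-|+|u_+|+|z|)\,|u_+-u_-| .
\end{equation}

Cutting a fan at the state $\cR(\xi)$ gives a left fan $(\sigma^-,\mu^-)$ and a right fan $(\sigma^+,\mu^+)$. They add up to $(\sigma,\mu)$, and each $\sigma_i^\pm$ is a non-negative multiple of $\sigma_i$. Glimm's amount of interaction is
$$
\Delta(\alpha,\alpha')=\sum_{i\ge l}|\alpha_i||\alpha'_l|-\sum_{i\ \text{gen.\ nonlinear}}\max(\alpha_i,0)\max(\alpha_i',0).
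$$
In each argument it is subadditive, additive under cuts, and not increased by $1-h\beta$. Moreover $0\le\Delta(\alpha,\alpha')\le|\alpha||\alpha'|$ and $\Delta(\sigma^-,\sigma^+)=0$. We need Glimm's interaction estimate for $\mu$ as well as for $\sigma$.

\begin{lemma}\label{lem:glimm}
Fix $z$. Let $(\alpha,m)$, $(\alpha',m')$ and $(\sigma,\mu)$ belong to the fans joining $u_-$ to $u_*$, $u_*$ to $u_+$, and $u_-$ to $u_+$. Then $|\sigma-\alpha-\alpha'|+|\mu-m-m'|\le C\Delta(\alpha,\alpha')$.
\end{lemma}

\begin{proof}
For fixed $u_-$ and $z$, the defect $F=(\sigma-\alpha-\alpha',\mu-m-m')$ is a $C^{1,1}$ function of $(\alpha,\alpha')$. Let $F_{i,l}$ be its value when we keep only the families $\le i$ of $\alpha$ and the families $\ge l$ of $\alpha'$. If $i<l$, or if $i=l$ and both $i$-waves are rarefactions, the two fans placed side by side form a single fan, and $F_{i,l}=0$. Hence
$$
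F=\sum_{i,l=1}^p\big(F_{i,l}-F_{i-1,l}-F_{i,l+1}+F_{i-1,l+1}\big).
$$
Each term is $O(|\alpha_i||\alpha_l'|)$, and it vanishes in the two cases above.
\end{proof}

\textbf{The scheme.} Let $t_n=nh$ and $x_j=j\Lambda h$, and fix numbers $\xi_n\in(-\Lambda,\Lambda)$. The nodes at time $t_n$ are the $x_j$ with $j\equiv n\pmod 2$, and $w^n$ will be constant between consecutive nodes. For a sequence $F^n(x)$, we let $F^h(t)=F^n$ on $[t_n,t_{n+1})$ and $F^h(t)=F^0$ for $t<0$. We denote by $\tilde F$ the convolution of $F^h$ with a standard mollifier at scale $h$, supported in $(0,h)\times(-h,h)$. Up to time $t_{n+1}$, the function $\tilde F$ depends only on $F^0,\dots,F^n$.

Let $w_0$ be the right-continuous function associated with $(u_0,z_0)$ by~\eqref{eq:w}. We set $w^0=w_0(x_j)$ on $(x_{j-1},x_{j+1})$ for odd $j$, and we take for $z(0)$ the mollification of $z_0$ at scale $h$. Given $w^0,\dots,w^n$, and $z$ on $[0,t_n]$, we proceed as follows.
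\begin{enumerate}
\item Let $z^n=z(t_n)$, and define $\phi^n$ and $u^n$ from $(w^n,z^n)$ by~\eqref{eq:w}. At each node, let $\cR^n_j$ be the fan joining $u^n(x_j-)$ to $u^n(x_j+)$ for the parameter $z^n(x_j)$. Let $(\sigma^n_j,\mu^n_j)$ be its strength and production, and set
$$
\mu^n=\sum_j\mu_j^n\delta_{x_j},\qquad S^n=-\mu^n+N(u^n,z^n)\p_x\phi^n .
$$
\item Extend $z$ to $[0,t_{n+1}]$ by solving~\eqref{eq:par} with $v=\tilde u$ and $S=\tilde S$.
\item Let $G=G(\tilde w,\tilde u,z)$, and let $G_j^n$ be its average over $(t_n,t_{n+1})\times(x_{j-1},x_{j+1})$. On $(x_{j-1},x_{j+1})$, for $j\equiv n$, set
$$
\hat w^n=\cR_j^n(\xi_n)+\phi^n(x_j),\qquad w^{n+1}=(1-h\beta)\hat w^n+hG_j^n .
$$
\end{enumerate}

\section{BV estimates and compactness}

We first bound the scheme on a time interval independent of $h$. We then use the correction to show that the variation of $w$ is damped, and finally we pass to the limit and iterate. Throughout,
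$$
\delta'=\|u_0\|_\infty+\|\p_xu_0\|_\ul+\|z_0\|_\infty,\qquad\delta=\delta'+\|\p_xz_0\|_\infty=\cN(u_0,z_0).
$$

\subsection{BV estimates on $w$}

We cut every fan $\cR_j^k$ at $\xi_k$. A node $(t_{k+1},x_j)$ receives the right part of the fan at $x_{j-1}$ and the left part of the fan at $x_{j+1}$. At this node we set
\begin{gather*}
\epsilon_j^k=\big|\sigma_j^{k+1}-(1-h\beta)(\sigma_{j-1}^{k,+}+\sigma_{j+1}^{k,-})\big|,\qquad
\hat\epsilon_j^k=\big|\mu_j^{k+1}-\mu_{j-1}^{k,+}-\mu_{j+1}^{k,-}\big|,\\
s_j^k=|\sigma_{j-1}^{k,+}|+|\sigma_{j+1}^{k,-}|,\qquad\Delta_j^k=\Delta(\sigma_{j-1}^{k,+},\sigma_{j+1}^{k,-}).
\end{gather*}
For such arrays we write $\langle\epsilon\rangle_n=\sup_y\sum_{k<n}\sum_{x_j\in[y,y+1]}\epsilon^k_j$. We identify $\sigma^k$ with the measure $\sum_j\sigma^k_j\delta_{x_j}$.

\begin{lemma}\label{lem:trace}
Suppose that the scheme is defined up to $t_n$, with $t_{n+1}\le1$. On $[0,t_{n+1}]\times\R$ let
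$$
\Sigma(t,x)=\frac1h\sum_{k\le n}\sum_j|\sigma_j^k|\,\one_{\{|t-t_k|\le2h,\ |x-x_j|\le(\Lambda+1)h\}} .
$$
Then $[\Sigma]+\max_{k\le n}\|\sigma^k\|_\ul\le C(\|\sigma^0\|_\ul+\langle\epsilon\rangle_n)$.
\end{lemma}

\begin{proof}
We put a mass $|\sigma^0_j|$ at $(0,x_j)$ and a mass $\epsilon_j^k$ at $(t_{k+1},x_j)$. The mass present at $(t_k,x_j)$ moves to $(t_{k+1},x_{j\pm1})$ in the proportions $|\sigma_j^{k,\pm}|/|\sigma_j^k|$, or in equal parts if $\sigma^k_j=0$. This defines weighted polygonal paths, which we extend by constants. They are $\Lambda$-Lipschitz.

Since $|\sigma_j^{k+1}|\le s_j^k+\epsilon_j^k$, by induction the paths through $(t_k,x_j)$ have total weight at least $|\sigma_j^k|$. The nodes of one path $\gamma$ of unit weight contribute at most $5h^{-1}\one_{\{|x-\gamma(t)|\le(3\Lambda+1)h\}}$ to $\Sigma$. On $[y,y+1]$, only the finitely many paths starting within a bounded distance of $y$ matter. Their total weight is at most $C(\|\sigma^0\|_\ul+\langle\epsilon\rangle_n)$.
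\end{proof}

We measure the two parts of the scheme by
\begin{align*}
X_n&=\max_{k\le n}\|w^k\|_\infty+\|\sigma^0\|_\ul+\langle\epsilon\rangle_n+\langle\hat\epsilon\rangle_n,\\
Z_n&=\delta+\|z\|_\infty+\|\p_xz\|_\infty+\|\p_tz\|_{3/2,\infty}+\|\p_{xx}z\|_{3/2,1}+\|I\p_tz\|_\infty+\|G\|_\infty .
\end{align*}
The norms in $Z_n$ are taken on $[0,t_n]$, and $Z_0=\delta$.

\begin{proposition}[Uniform bounds]\label{prop:bounds}
There are a rational $\tau\in(0,1]$ and $\delta_1,C>0$ with the following property. Let $\delta\le\delta_1$, and let $h$ be small with $\tau/h\in\mathbb N$. Then, for every choice of the $\xi_n$, the scheme is defined on $[0,\tau]$ and $X_n+Z_n\le C\delta$. Moreover
\begin{gather}
\|w^{k+1}-w^k\|_\ul+\|\phi^{k+1}-\phi^k\|_\infty\le Ch\delta,\label{eq:time}\\
\|\p_xz(\tau)\|_\infty\le\tfrac34\|\p_xz_0\|_\infty+C\delta',\label{eq:zdecay}\\
\epsilon_j^k\le e_j^k+C\int_{t_k}^{t_{k+1}}\!\!\int_{x_{j-2}}^{x_{j+2}}|\p_xG|,\qquad\text{where } e^k_j\ge0 \text{ and }\langle e\rangle_{\tau/h}\le C\delta^2.\label{eq:eps}
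\end{gather}
\end{proposition}

\begin{proof}
Until the last step, the constants do not depend on $\tau\le\tau_0$. Assume that the scheme is defined up to $t_n<\tau$, with $X_n+Z_n$ small.

\emph{Step 1: increments.} For $k<n$ and $j\equiv k$, we have on $(x_{j-1},x_{j+1})$
\begin{equation}\label{eq:incr}
|w^{k+1}-w^k|\le C|\sigma_j^k|+Ch(X_n+Z_n).
\end{equation}
Lemma~\ref{lem:trace}, formula~\eqref{eq:w} and the bound on $I\p_tz$ then give
\begin{equation}\label{eq:incr2}
\|w^{k+1}-w^k\|_\ul+\|\phi^{k+1}-\phi^k\|_\infty\le Ch(X_n+Z_n).
\end{equation}
For $k\le n$ we have $\|z^k\|_\infty\le\delta'+\tau^{1/3}Z_n$. Since $\p_x\phi^k=(1-J)(Ku^k+Pz^k)$, this gives $\|\phi^k\|_{W^{1,\infty}}\le C(\delta'+X_n+\tau^{1/3}Z_n)$.

\emph{Step 2: the parabolic step.} On $[0,t_{n+1}]$ we have $|\p_x\tilde w|+|\tilde\mu|\le C\Sigma$. By Step~1, $|\p_t\tilde w|+|\p_t\tilde\phi|\le C\Sigma+C(X_n+Z_n)$. Thus $v=\tilde u$ satisfies the hypothesis of Proposition~\ref{prop:z}, and
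\begin{equation}\label{eq:Sbound}
[\tilde S]\le C(\delta'+X_n+\tau^{1/3}Z_n).
\end{equation}
To decompose $\p_t\tilde S$, we write
$$
\mu^{k+1}-\mu^k=\p_x\sum_{j\equiv k}\big(\mu_j^{k,-}\one_{(x_{j-1},x_j)}-\mu_j^{k,+}\one_{(x_j,x_{j+1})}\big)+\sum_{j\equiv k+1}\big(\mu_j^{k+1}-\mu_{j-1}^{k,+}-\mu_{j+1}^{k,-}\big)\delta_{x_j}.
$$
After mollification, the first sum gives a term $\p_xS'$ with $|S'|\le C\Sigma$. We put the second sum in $S''$, where it contributes at most $C\langle\hat\epsilon\rangle_n$ to $\|S''\|_{1,1}$. We also put in $S''$ the increments of $N(u^k,z^k)(1-J)(Ku^k+Pz^k)$. By~\eqref{eq:incr2} and $\|\p_tz\|_{1,\infty}\le\tau^{1/3}Z_n$, they contribute at most $C\tau^{1/3}(X_n+Z_n)$.

Proposition~\ref{prop:z} now defines $z$ on $[0,t_{n+1}]$. Together with~\eqref{eq:G}, it gives
\begin{equation}\label{eq:Z}
Z_{n+1}\le C_2(\delta+X_n+\tau^{1/3}Z_n).
\end{equation}
Let $\bar\delta=X_n+Z_{n+1}$. Then~\eqref{eq:incr} and~\eqref{eq:incr2} also hold for $k=n$, with $\bar\delta$ in place of $X_n+Z_n$. In particular $\|w^{n+1}\|_\infty\le C\bar\delta$, and the fans at time $t_{n+1}$ are defined. Differentiating~\eqref{eq:G} and using H\"older's inequality in time, we get
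\begin{equation}\label{eq:Gcrude}
\|\p_xG\|_{1,1}\le C\tau^{1/3}\bar\delta .
\end{equation}

\emph{Step 3: one interaction.} We regard $(\sigma,\mu)$ as a $C^{1,1}$ function of the left value of $w$, of the jump $d$ of $w$, and of the parameter $\zeta=(\phi,z)$. It vanishes for $d=0$, so its derivatives in the left value and in $\zeta$ are $O(|d|)$.

Let $k\le n$, and consider the three states $\hat w^k(x_{j-1})$, $w^k(x_j)$, $\hat w^k(x_{j+1})$. They are joined by the two incoming fans, with parameters $\zeta^k(x_{j-1})$ and $\zeta^k(x_{j+1})$. These parameters differ from $\zeta^{k+1}(x_j)$ by at most $C\vartheta_j^k$, where
$$
\vartheta_j^k=h\bar\delta+\int_{t_k}^{t_{k+1}}|\p_tz(t,x_j)|\,dt .
$$
Replacing both by $\zeta^{k+1}(x_j)$ changes the strengths, the productions and $\Delta^k_j$ by $O(s_j^k\vartheta_j^k)$. We then apply Lemma~\ref{lem:glimm}.

It remains to pass from $\hat w^k$ to $w^{k+1}$. This changes the left value by $O(h\bar\delta)$. It changes the jump $d=O(s^k_j)$ by $-h\beta d+h(G^k_{j+1}-G^k_{j-1})$. Since $\p_d\sigma=1+O(\bar\delta)$ and $d=\sigma+O(\bar\delta|d|)$, we obtain
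\begin{equation}\label{eq:local}
\epsilon_j^k\le Cb^k_j,\qquad\hat\epsilon_j^k\le C(b_j^k+hs_j^k),\qquad
b_j^k:=\Delta_j^k+s_j^k\vartheta_j^k+\int_{t_k}^{t_{k+1}}\!\!\int_{x_{j-2}}^{x_{j+2}}|\p_xG| .
\end{equation}
By Lemma~\ref{lem:trace}, $\|\sigma^k\|_\ul\le C\bar\delta$ for $k\le n$. Hence $\langle s\vartheta\rangle_{n+1}\le C\bar\delta(\bar\delta+\|\p_tz\|_{1,\infty})\le C\bar\delta^2$. Using $\Delta^n_j\le(s^n_j)^2$ and~\eqref{eq:Gcrude} in~\eqref{eq:local}, we also get $\|\sigma^{n+1}\|_\ul\le C\bar\delta$.

\emph{Step 4: Glimm's potential.} Fix $y$. Let $\mathcal T_k$ be the set of nodes at time $t_k$ within distance $\Lambda(t_{n+1}-t_k)$ of $[y,y+1]$, and let
$$
Q^k=\sum_{j<j'\text{ in }\mathcal T_k}\Delta(\sigma_j^k,\sigma_{j'}^k).
$$
In $Q^{k+1}$, replace each fan by $1-h\beta$ times the sum of its incoming parts. This costs at most $C\bar\delta\sum_{\mathcal T_{k+1}}\epsilon_j^k$. Now drop the factors $1-h\beta$ and expand by subadditivity. The two parts of one old fan contribute zero. Every other pair of parts is already counted in $Q^k$, and the pairs which meet at a node of $\mathcal T_{k+1}$ no longer appear. Therefore
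$$
Q^{k+1}\le Q^k-\sum_{\mathcal T_{k+1}}\Delta_j^k+C\bar\delta\sum_{\mathcal T_{k+1}}\epsilon_j^k .
$$
We sum over $k\le n$, and we use $Q^0\le C\bar\delta^2$, \eqref{eq:local} and~\eqref{eq:Gcrude}. For small $\bar\delta$ the terms $C\bar\delta\Delta_j^k$ are absorbed, and
\begin{equation}\label{eq:quad}
\langle\Delta+s\vartheta\rangle_{n+1}\le C\bar\delta^2 .
\end{equation}
Thus $\langle\epsilon\rangle_{n+1}+\langle\hat\epsilon\rangle_{n+1}\le C(\tau^{1/3}+\bar\delta)\bar\delta$. We also have $\|w^k\|_\infty\le\|w^k\|_\ul+C\|\sigma^k\|_\ul$ and $X_0\le C\delta'$. With~\eqref{eq:incr2} and Lemma~\ref{lem:trace}, this yields
\begin{equation}\label{eq:X}
X_{n+1}\le C_1\delta'+C(\tau^{1/3}+\bar\delta)\bar\delta .
\end{equation}

\emph{Step 5: conclusion.} We may assume $X_0\le C_1\delta'$ and $C_2\ge1$. If $\tau$ and $\delta_1$ are small, then~\eqref{eq:Z} and~\eqref{eq:X} propagate the bounds $X_n\le2C_1\delta$ and $Z_n\le2C_2(1+2C_1)\delta$ up to time $\tau$. Now~\eqref{eq:time} is~\eqref{eq:incr2}, and~\eqref{eq:eps} follows from~\eqref{eq:local} and~\eqref{eq:quad}. Finally, \eqref{eq:z2}, \eqref{eq:Sbound} and~\eqref{eq:X} give
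$$
\|\p_xz(\tau)\|_\infty\le\tfrac12\|\p_xz_0\|_\infty+C\tau^{-1/2}\delta'+C(\tau^{1/3}+\delta)\delta .
$$
We fix $\tau$ and $\delta_1$ so that the last term is at most $\delta/4$, which proves~\eqref{eq:zdecay}.
\end{proof}

From now on $\tau$ is fixed. The bound~\eqref{eq:Gcrude} alone would let the variation grow by a fixed factor on each interval of length $\tau$. The choice of $P$ and $K$ prevents this. We set
$$
\mathsf e_y(x)=e^{-\beta_0|x-y|/\Lambda},\qquad V(w)=\sup_y\int_\R\mathsf e_y\,|\p_xw|,\qquad\|F\|_{(y)}=\int_0^\tau\!\!\int_\R\mathsf e_y|F| .
$$
The quantity $V(w)$ is comparable to $\|\p_xw\|_\ul$.

\begin{proposition}[Damping of the variation]\label{prop:damp}
In the setting of Proposition~\ref{prop:bounds}, for all $y\in\R$ and $0<\varepsilon\le1$,
$$
\int_\R\mathsf e_y\,|\p_xw^h(\tau)|\le e^{-\beta_0(\tau-h)}V(w_0)+C\big(\delta^2+\varepsilon\delta+\varepsilon^{-1}\Omega_y\big),\qquad\Omega_y=\|\tilde u\|_{(y)}+\|\tilde z\|_{(y)}+\|z\|_{(y)} .
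$$
\end{proposition}

\begin{proof}
We write $F\approx F'$ when $\|F-F'\|_{(y)}\le C(\delta^2+\Omega_y+\|\p_xz\|_{(y)})$. The operators $J$ and $J\p_x$ are bounded for $\|\cdot\|_{(y)}$. The functions $\p_x\tilde u$, $\p_tz$ and $\p_{xx}z$ are $O(\delta)$ in this norm, while $\tilde u$, $z$ and $\p_xz$ are $O(\delta)$ uniformly. So, modulo $\approx$, all coefficients can be frozen at the origin.

We have $\p_x\tilde\phi=(1-J)(K\tilde u+P\tilde z)\approx0$, hence $\p_x\tilde w\approx\p_x\tilde u$. By~\eqref{eq:first}, $\tilde S\approx-\bar N\p_x\tilde w+\bar N\p_x\tilde\phi=-\bar N\p_x\tilde u$. Equation~\eqref{eq:par} therefore gives
\begin{equation}\label{eq:zxx}
\bar B\p_{xx}z\approx\bar E\p_tz+\bar N\p_x\tilde u .
\end{equation}
Since $J\p_x\tilde u\approx0$ and $J\p_{xx}z\approx0$, this implies $J\p_tz\approx0$. We now differentiate~\eqref{eq:G}, and we use~\eqref{eq:zxx}, the definition of $P$, and~\eqref{eq:K}:
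$$
\p_xG\approx(\beta-KA+AK)\p_x\tilde u+\big(P\p_tz-\bar f_z\p_{xx}z\big)\approx(\beta-KA+AK-D)\p_x\tilde u=0 .
$$
On each unit interval, $\|\p_xz\|_{L^1}\le C(\varepsilon\|\p_{xx}z\|_{L^1}+\varepsilon^{-1}\|z\|_{L^1})$. Hence
$$
\|\p_xG\|_{(y)}\le C(\delta^2+\varepsilon\delta+\varepsilon^{-1}\Omega_y).
$$

Let $L^k=\sum_j\mathsf e_y(x_j)|\sigma_j^k|$. Moving from $x_j$ to $x_{j\pm1}$ multiplies the weight by at most $e^{\beta_0h}$. By~\eqref{eq:beta},
$$
L^{k+1}\le e^{-\beta_0h}L^k+\sum_j\mathsf e_y(x_j)\epsilon_j^k .
$$
With~\eqref{eq:eps} this gives $L^{\tau/h}\le e^{-\beta_0\tau}L^0+C\delta^2+C\|\p_xG\|_{(y)}$. By~\eqref{eq:first}, $L^k$ differs from $\int\mathsf e_y|\p_xw^k|$ by $O(\delta^2)$. Since $\int\mathsf e_y|\p_xw^0|\le e^{\beta_0h}V(w_0)$, the result follows.
\end{proof}

\subsection{Compactness and global solutions}

\begin{proposition}\label{prop:local}
If $\delta\le\delta_1$, there is an entropy solution on $[0,\tau]$, periodic if the data are $1$-periodic, such that
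$$
\cN(u(t),z(t))\le C\delta,\qquad\|(u,z)(t)-(u,z)(s)\|_\ul\le C\delta|t-s|^{1/3}.
$$
It satisfies~\eqref{eq:zdecay}. With $w$ given by~\eqref{eq:w}, it also satisfies, for $0<\varepsilon\le1$,
\begin{equation}\label{eq:Vdecay}
V(w(\tau))\le e^{-\beta_0\tau}V(w_0)+C\Big(\delta^2+\varepsilon\delta+\varepsilon^{-1}\sup_{t\le\tau}\|(u,z)(t)\|_\ul\Big).
\end{equation}
\end{proposition}

\begin{proof}
We let $h\to0$ with $\tau/h$ and $1/(2\Lambda h)$ integers, so that the scheme preserves periodicity.

\emph{Step 1: choice of the samples.} Let $(\Theta,\Xi)$ be one of the pairs $(u,f)$, $(a,g)$, $(\psi,\chi)$, and let $\varphi\in C_c^\infty((0,\tau)\times\R)$. We define
$$
\mathcal D_n=h\sum_j\varphi(t_n,x_j)\Big(2\Lambda\,\Theta\big(\cR_j^n(\xi_n),z^n(x_j)\big)-\int_{-\Lambda}^\Lambda\Theta\big(\cR_j^n(\xi),z^n(x_j)\big)\,d\xi\Big).
$$
The bracket is $O(|\sigma_j^n|)$, so $|\mathcal D_n|\le C_\varphi h$. Take the $\xi_n$ independent and uniformly distributed. Since $\cR_j^n$ and $z^n$ depend only on $\xi_0,\dots,\xi_{n-1}$, the $\mathcal D_n$ are martingale differences, and $\mathbb E|\sum_n\mathcal D_n|^2\le C_\varphi h$. We can therefore choose the samples for each $h$ so that $\sum_n\mathcal D_n\to0$ for the three pairs and for a countable dense set of test functions.

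\emph{Step 2: compactness.} We use Proposition~\ref{prop:bounds} and the theorems of Helly and Ascoli. Along a subsequence, $w^h(t)\to w(t)$ in $L^1_{\rm loc}$ for every $t$, and the functions $z$ and $z^h$ converge locally uniformly to a limit, still denoted by $z$. Their space derivatives converge weakly-$*$ in $L^\infty$, and $\p_tz$ converges weakly in $L^{3/2}_{\rm loc}$.

By the Neumann series and~\eqref{eq:time}, $\phi^h$ converges to a function $\phi$ which is Lipschitz in $(t,x)$, and~\eqref{eq:w} holds with $u=w-\phi$. The functions $u^h$, $\tilde u$, $\tilde w$, $\hat w^h$ and $\p_x\phi^h$ are bounded, and they converge in $L^1_{\rm loc}$ to $u$, $u$, $w$, $w$ and $\p_x\phi$. The stated estimates follow by lower semicontinuity. For~\eqref{eq:Vdecay}, we pass to the limit in Proposition~\ref{prop:damp} at fixed $y$, and then take the supremum.

We may assume that the measures formed by the productions of the three pairs converge weakly. We denote their limits by $\mu_\Theta$, so that $\mu_u=0$ and $\mu_\psi\le0$. Both~\eqref{eq:par} and~\eqref{eq:G} are linear in the derivatives of $z$. Hence, in the limit,
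\begin{gather}
E\p_tz+H\p_xz=\p_x(B\p_xz)-\mu_a+N\p_x\phi,\label{eq:limz}\\
G^h-\beta\hat w^h\rightharpoonup\Phi+f_u\p_x\phi-f_z\p_xz,\qquad\Phi:=I(P\p_tz-K\p_xf)\in L^\infty.\label{eq:limG}
\end{gather}
Here $G^h$ is the step function with values $G^n_j$.

\emph{Step 3: a chain rule.} Let $\hat u^n=\hat w^n-\phi^n$. By summation by parts, $\langle\p_t\Theta,\varphi\rangle$ is the limit of $T_1+T_2$, where
\begin{align*}
T_1&=\sum_n\int\varphi(t_n,x)\big(\Theta(u^{n+1},z^{n+1})-\Theta(\hat u^n,z^n)\big)\,dx,\\
T_2&=\sum_n\int\varphi(t_n,x)\big(\Theta(\hat u^n,z^n)-\Theta(u^n,z^n)\big)\,dx .
\end{align*}
We have $u^{n+1}-\hat u^n=h(G^n-\beta\hat w^n)-(\phi^{n+1}-\phi^n)$. By the mean value formula, $T_1$ pairs weakly convergent difference quotients with coefficients which are bounded and converge in measure. So, by~\eqref{eq:limG},
$$
T_1\to\iint\varphi\,\Big(\Theta_u\big(\Phi-\p_t\phi+f_u\p_x\phi-f_z\p_xz\big)+\Theta_z\p_tz\Big).
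$$

In $T_2$, on each cell $(x_{j-1},x_{j+1})$, we freeze $\varphi$, $\phi^n$ and $z^n$ at $x_j$. The error is $O(h^2|\sigma_j^n|)$ per cell, hence $O(h)$ in total. Let $\Xi_j^n$ be the jump of $\Xi(u^n,z^n)$ at $x_j$. By~\eqref{eq:prod},
$$
T_2=\sum_n\mathcal D_n+h\sum_{n,j}\varphi(t_n,x_j)\big((\mu_\Theta)_j^n-\Xi_j^n\big)+O(h).
$$
Between the nodes $\p_xu^n=-\p_x\phi^n$, so that $\sum_j\Xi_j^n\delta_{x_j}=\p_x\Xi(u^n,z^n)+\Xi_u\p_x\phi^n-\Xi_z\p_xz^n$. Letting $h\to0$, we conclude that
\begin{equation}\label{eq:chain}
\p_t\Theta+\p_x\Xi=\mu_\Theta+\Theta_u(\Phi-\p_t\phi)+(\Theta_uf_u-\Xi_u)\p_x\phi+\Theta_z\p_tz+(\Xi_z-\Theta_uf_z)\p_xz .
\end{equation}

\emph{Step 4: the equations.} For the pair $(u,f)$, \eqref{eq:chain} says that $R:=\p_tu+\p_xf$ equals the bounded function $\Phi-\p_t\phi$. On the other hand, $\p_t\phi=I(K\p_tu+P\p_tz)$ gives $\Phi-\p_t\phi=-KIR$. Thus $(1+KI)R=0$, and $R=0$. This proves~\eqref{eq:u} and $\Phi=\p_t\phi$.

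For the pair $(a,g)$, \eqref{eq:chain} now reads $\p_ta+\p_xg=\mu_a-N\p_x\phi+E\p_tz+H\p_xz$. By~\eqref{eq:limz}, this is~\eqref{eq:z}.

For the pair $(\psi,\chi)$, \eqref{eq:chain} and~\eqref{eq:psi} give $\p_t\psi+\p_x\chi\le-a\cdot\p_tz-g\cdot\p_xz$. Since $z\in W^{1,3/2}_{\rm loc}$ and $a$, $g$, $B\p_xz$ are bounded, we may multiply~\eqref{eq:z} by $z$:
$$
\p_t(z\cdot a)+\p_x(z\cdot g)=a\cdot\p_tz+g\cdot\p_xz+\p_x(z\cdot B\p_xz)-\p_xz\cdot B\p_xz .
$$
The sum of the last two relations is~\eqref{eq:entropy}.
\end{proof}

It remains to iterate this proposition.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The $L^2$ norms below are taken on $\R$ in case (a) and on one period in case (b).

\emph{Step 1: the entropy bound.} Near the origin, $\eta$ is comparable to $|(u,z)|^2$ and $|q|\le C\eta$. In case (b) we integrate~\eqref{eq:entropy} over a period. In case (a) we test it with $e^{-\varepsilon|x|}$, apply the inequalities of Young and Gronwall, and let $\varepsilon\to0$. For $0\le t_0\le t$ in the interval of existence, we obtain
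\begin{equation}\label{eq:L2}
\|(u,z)(t)\|_{L^2}^2+\int_{t_0}^t\|\p_xz\|_{L^2}^2\le C\|(u,z)(t_0)\|_{L^2}^2 .
\end{equation}

\emph{Step 2: iteration.} Let $\cN_k$ be the size of the solution at time $k\tau$. As long as $\cN_k\le\delta_1$, Proposition~\ref{prop:local} extends the solution to $[k\tau,(k+1)\tau]$. The result is an entropy solution, by continuity in $L^1_{\rm loc}$. For a small $\varepsilon_1>0$ we set
$$
V_k=V(w(k\tau)),\qquad Y_k=V_k+\varepsilon_1\|\p_xz(k\tau)\|_\infty,\qquad\mathcal W_k=\sup_{k\tau\le t\le(k+1)\tau}\|(u,z)(t)\|_\ul .
$$
At any time and for $0<\varepsilon\le1$,
$$
\|u\|_\infty+\|\p_xu\|_\ul\le C\big(V(w)+\|(u,z)\|_\ul\big),\qquad\|z\|_\infty\le\varepsilon\|\p_xz\|_\infty+\varepsilon^{-1}\|z\|_\ul .
$$
In particular $\cN_k\le C\varepsilon_1^{-1}Y_k+C\|(u,z)(k\tau)\|_\ul$. With these bounds, \eqref{eq:Vdecay} and~\eqref{eq:zdecay} give
$$
Y_{k+1}\le(e^{-\beta_0\tau}+C\varepsilon_1)V_k+\tfrac34\varepsilon_1\|\p_xz(k\tau)\|_\infty+C\big((\delta_1+\varepsilon)\cN_k+\varepsilon^{-1}\mathcal W_k\big).
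$$
We first fix $\varepsilon_1$ with $e^{-\beta_0\tau}+C\varepsilon_1<1$. We then take $\varepsilon$ small and decrease $\delta_1$. For some $\lambda\in(0,1)$ this yields
\begin{equation}\label{eq:rec}
Y_{k+1}\le\lambda Y_k+C\,\mathcal W_k .
\end{equation}
We have $Y_0\le C\delta_*$, and $\mathcal W_k\le C\delta_*$ by~\eqref{eq:L2}. Hence $Y_{k+1}+\cN_{k+1}\le C\delta_*$, with $C$ independent of $k$. If $C\delta_0\le\delta_1$, the iteration never stops. This proves global existence and the uniform bound. By~\eqref{eq:rec}, it only remains to show that $\mathcal W_k\to0$, exponentially fast in case (b).

\emph{Step 3: decay on the line.} The system reads $\p_tU+\p_x\mathcal F=0$, with $\mathcal F=(f,g-B\p_xz)$. For $r\in\mathbb C^{d_1}$ let $\mathcal A_0r=(r,\bar a_ur)$ and $\mathcal A_1r=(Ar,\bar g_ur)$. Suppose that $(s\mathcal A_0+\xi\mathcal A_1)r=0$ for some $r\ne0$ and some real $(s,\xi)\ne0$. Then $r$ is an eigenvector of $A$ with $\bar Nr=0$, which (A3) forbids. By homogeneity,
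\begin{equation}\label{eq:elliptic}
|(s\mathcal A_0+\xi\mathcal A_1)r|\ge c(|s|+|\xi|)|r| .
\end{equation}

Let $F^\sharp(x)=F(x+1)-F(x)$. Then $U^\sharp=\mathcal A_0u^\sharp+R_0$ and $\mathcal F^\sharp=\mathcal A_1u^\sharp+R_1$, where at each time
$$
\|R_0\|_{L^2}+\|R_1\|_{L^2}\le C\big(\delta_*\|u^\sharp\|_{L^2}+\|\p_xz\|_{L^2}\big).
$$
We extend these functions by zero outside $[0,T]$ and take the Fourier transform in $(t,x)$. By~\eqref{eq:elliptic},
$$
|\widehat{u^\sharp}|\le C\big(|\hat R_0|+|\hat R_1|\big)+C\,\frac{|e^{i\xi}-1|}{|s|+|\xi|}\Big(|\widehat{U(0)}(\xi)|+|\widehat{U(T)}(\xi)|\Big).
$$
The square of the quotient has an integral in $s$ which is bounded uniformly in $\xi$. For small $\delta_*$, Plancherel's theorem and~\eqref{eq:L2} then give $\int_0^T\|(u,z)^\sharp\|_{L^2}^2\,dt\le C\delta_*^2$ for every $T$.

The solution is uniformly continuous in time for the norm $\|\cdot\|_\ul$, so $\|(u,z)^\sharp(t)\|_\ul\to0$. Finally, comparing $l$ consecutive unit intervals gives
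$$
\|F\|_\ul\le l\,\|F^\sharp\|_\ul+l^{-1/2}\|F\|_{L^2}.
$$
Letting $t\to\infty$ and then $l\to\infty$, we get $\mathcal W_k\to0$.

\emph{Step 4: decay for periodic data.} The means of $u$ and $a$ remain zero. Since $a=\bar a_uu+\bar Ez+O(\delta_*|(u,z)|)$, Poincar\'e's inequality gives $\|z\|_{L^2}\le C(\|\p_xz\|_{L^2}+\delta_*\|u\|_{L^2})$. We can thus repeat Step~3 on $[t_0,T]$, with $u,U,\mathcal F$ in place of their differences and with Fourier series in $x$. Only the modes $|\xi|\ge2\pi$ occur in $u$, and for these $\int(|s|+|\xi|)^{-2}ds\le C$. We obtain, for all $t_0\ge0$,
$$
\int_{t_0}^\infty\|(u,z)\|_{L^2}^2\,dt\le C\|(u,z)(t_0)\|_{L^2}^2 .
$$
By Gronwall's lemma, the left-hand side is at most $C\delta_*^2e^{-ct_0}$. By~\eqref{eq:L2}, it also controls $\|(u,z)(t_0+1)\|_{L^2}^2$. Hence $\mathcal W_k\le C\delta_*e^{-ck}$, and~\eqref{eq:rec} completes the proof.
\end{proof}

\begin{thebibliography}{99}\small

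\bibitem{CD} G.-Q. Chen and C. M. Dafermos, \emph{The vanishing viscosity method in one-dimensional thermoelasticity}, Trans. Amer. Math. Soc., 347 (1995), pp.~531--541.

\bibitem{CFK} E. Chiodaroli, E. Feireisl and O. Kreml, \emph{On the weak solutions to the equations of a compressible heat conducting gas}, Ann. Inst. H. Poincar\'e C, 32 (2015), pp.~225--243.

\bibitem{Daf06} C. M. Dafermos, \emph{Hyperbolic systems of balance laws with weak dissipation}, J. Hyperbolic Differ. Equ., 3 (2006), pp.~505--527.

\bibitem{Daf13} C. M. Dafermos, \emph{Redistribution of damping in hyperbolic systems of conservation laws}, Atti Accad. Peloritana Pericolanti, 91, Suppl.~1 (2013), A7.

\bibitem{Daf16} C. M. Dafermos, \emph{BV solutions for hyperbolic balance laws with periodic initial data}, Bull. Inst. Math. Acad. Sin. (N.S.), 11 (2016), pp.~131--144.

\bibitem{DH82} C. M. Dafermos and L. Hsiao, \emph{Hyperbolic systems of balance laws with inhomogeneity and dissipation}, Indiana Univ. Math. J., 31 (1982), pp.~471--491.

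\bibitem{DH86} C. M. Dafermos and L. Hsiao, \emph{Development of singularities in solutions of the equations of nonlinear thermoelasticity}, Quart. Appl. Math., 44 (1986), pp.~463--474.

\bibitem{Eid} S. D. Eidelman, \emph{Parabolic Systems}, North-Holland, 1969.

\bibitem{ES} C. Elbar and F. Santambrogio, \emph{A cross-diffusion system with independent drifts and fast diffusion}, arXiv preprint, 2025.

\bibitem{Glimm} J. Glimm, \emph{Solutions in the large for nonlinear hyperbolic systems of equations}, Comm. Pure Appl. Math., 18 (1965), pp.~697--715.

\bibitem{Hoff} D. Hoff, \emph{Global well-posedness of the Cauchy problem for the Navier--Stokes equations of nonisentropic flow with discontinuous initial data}, J. Differential Equations, 95 (1992), pp.~33--74.

\bibitem{HM} W. J. Hrusa and S. A. Messaoudi, \emph{On formation of singularities in one-dimensional nonlinear thermoelasticity}, Arch. Rational Mech. Anal., 111 (1990), pp.~135--151.

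\bibitem{Kanel} Ya. I. Kanel', \emph{On a model system of equations of one-dimensional gas motion}, Differ. Uravn., 4 (1968), pp.~721--734.

\bibitem{Kaw} S. Kawashima, \emph{Systems of a hyperbolic-parabolic composite type, with applications to the equations of magnetohydrodynamics}, doctoral thesis, Kyoto University, 1984.

\bibitem{KO} S. Kawashima and M. Okada, \emph{Smooth global solutions for the one-dimensional equations in magnetohydrodynamics}, Proc. Japan Acad. Ser. A, 58 (1982), pp.~384--387.

\bibitem{KS88} S. Kawashima and Y. Shizuta, \emph{On the normal form of the symmetric hyperbolic-parabolic systems associated with the conservation laws}, Tohoku Math. J., 40 (1988), pp.~449--464.

\bibitem{Lax} P. D. Lax, \emph{Hyperbolic systems of conservation laws II}, Comm. Pure Appl. Math., 10 (1957), pp.~537--566.

\bibitem{Liu77} T.-P. Liu, \emph{The deterministic version of the Glimm scheme}, Comm. Math. Phys., 57 (1977), pp.~135--148.

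\bibitem{LY} T.-P. Liu and S.-H. Yu, \emph{Navier--Stokes equations in gas dynamics: Green's function, singularity, and well-posedness}, Comm. Pure Appl. Math., 75 (2022), pp.~223--348.

\bibitem{LZ} T.-P. Liu and Y. Zeng, \emph{Large time behavior of solutions for general quasilinear hyperbolic-parabolic systems of conservation laws}, Mem. Amer. Math. Soc., 125 (1997).

\bibitem{MZ} C. Mascia and K. Zumbrun, \emph{Stability of large-amplitude viscous shock profiles of hyperbolic-parabolic systems}, Arch. Ration. Mech. Anal., 172 (2004), pp.~93--131.

\bibitem{MP} A. R. M\'esz\'aros and G. Parker, arXiv:2504.18484, 2025.

\bibitem{Serre} D. Serre, \emph{Systems of Conservation Laws 1}, Cambridge University Press, 1999.

\bibitem{Serre10} D. Serre, \emph{The structure of dissipative viscous system of conservation laws}, Phys. D, 239 (2010), pp.~1381--1386.

\bibitem{SK85} Y. Shizuta and S. Kawashima, \emph{Systems of equations of hyperbolic-parabolic type with applications to the discrete Boltzmann equation}, Hokkaido Math. J., 14 (1985), pp.~249--275.

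\bibitem{WYZ} H. Wang, S.-H. Yu and X. Zhang, \emph{Global well-posedness of compressible Navier--Stokes equation with $BV\cap L^1$ initial data}, Arch. Ration. Mech. Anal., 245 (2022), pp.~375--477.

\bibitem{Winkler} M. Winkler, \emph{A simple model for one-dimensional nonlinear thermoelasticity: Well-posedness in rough-data frameworks}, arXiv:2602.05963, 2026.

\end{thebibliography}
\end{document}
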